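\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ehr}{ehr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}

\title{The classical inequalities characterize Ehrhart polynomials up to dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the Ehrhart polynomials of $d$-dimensional lattice polytopes up to a dilation factor which is polynomial in $d$. More precisely, if the $h^*$-vector of an integer-valued polynomial $p$ with $p(0)=1$ is nonnegative and satisfies Hibi's inequalities, then $p(kn)$ is an Ehrhart polynomial for every $k\ge Cd^{28}$, where $C$ is an absolute constant. This fails for every $k<d$. The proof realizes all the integer points of an explicit full-dimensional polyhedron as $h^*$-vectors. In particular, in every dimension a positive proportion of the nonnegative integer vectors $(1,h_1,\dots,h_d)$ are $h^*$-vectors.
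\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}
Let $P\subset\R^d$ be a \emph{lattice polytope} of dimension $d$, so that its vertices lie in $\Z^d$. By a theorem of Ehrhart \cite{Ehr62}, the number of lattice points of $nP$ is a polynomial $\ehr_P(n)$ of degree $d$. For a vector $h=(h_0,\dots,h_d)$ we put
\[
p_h(n)=\sum_{i=0}^d h_i\binom{n+d-i}{d}.
\]
The map $h\mapsto p_h$ identifies $\Z^{d+1}$ with the group of integer-valued polynomials of degree at most $d$. The vector $h$ with $p_h=\ehr_P$ is the \emph{$h^*$-vector} of $P$, and the sum of its entries is the normalized volume of $P$.

The classification problem of Ehrhart Theory, which is the starting point of the paper \cite{BH18} of Balletti and Higashitani, is the following.

\begin{quest}\label{quest}
Which integer vectors are $h^*$-vectors of $d$-dimensional lattice polytopes?
\end{quest}

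A complete answer is known only for $d\le2$.

\begin{thm}[Scott \cite{Sco76}]
A vector $(1,h_1,h_2)$ of nonnegative integers is the $h^*$-vector of a lattice polygon if and only if $h_2=0$, or $h_2\le h_1\le 3h_2+3$, or $(h_1,h_2)=(7,1)$.
\end{thm}

In higher dimensions many necessary conditions have been found. Among them are the linear inequalities of Stanley \cite{Sta80,Sta91}, Hibi \cite{Hib90,Hib94} and Stapledon \cite{Sta09,Sta16}. Treutlein \cite{Tre10} extended Scott's upper bound on $h_1$ to the $h^*$-vectors $(1,h_1,h_2,0,\dots,0)$, and Balletti--Higashitani \cite{BH18} extended it to all $h^*$-vectors with $h_3=0$. Further conditions which are independent of the dimension appear in \cite{HKN17,Hig18,Tsu26}.

Much less is known about sufficient conditions. The existing results treat special families, such as vectors of degree two \cite{HT09} or of small volume \cite{HHL12}, or they control only part of the data. The closest to this paper is the recent theorem of Liu--Tao--Xin \cite{LTX26}, which answers a question from \cite{HHTY19}: the coefficients of $n,\dots,n^{d-2}$ in an Ehrhart polynomial can have any signs. Its proof uses simplices with Ehrhart polynomial $an^d+\sum_{i<d}\binom di n^i$, in which one coefficient varies while the others stay fixed. We are not aware of an earlier result which, in arbitrary dimension, realizes all the integer points of a full-dimensional region.

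We call $h\in\Z^{d+1}$ \emph{admissible} if $h_0=1$ and
\begin{equation}\label{eq:adm}
h_i\ge0\quad\text{and}\quad h_d+\dots+h_{d+1-i}\le h_0+\dots+h_i\qquad\text{for } 1\le i\le d.
\end{equation}
Every $h^*$-vector is admissible, by Stanley \cite{Sta80} and Hibi \cite{Hib90}. Dilating $P$ by $k$ replaces $\ehr_P(n)$ by $\ehr_P(kn)$. Our main result says that every other restriction on $h^*$-vectors, whether linear, nonlinear or arithmetic, disappears after a dilation of polynomial size.

\begin{thm}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $d\ge2$ and let $h\in\Z^{d+1}$ be admissible. Then for every integer $k\ge Cd^{28}$ there exists a $d$-dimensional lattice polytope $P$ such that
\[
\ehr_P(n)=p_h(kn).
\]
Moreover, for each $1\le k<d$ there are admissible vectors for which no such polytope exists.
\end{thm}

The threshold does not depend on $h$, and its growth in $d$ is optimal up to the exponent, which we have not tried to minimize. We deduce Theorem~\ref{thm:main} from a statement which involves no dilation. It gives one system of inequalities which is necessary for one value of a parameter and sufficient for another.

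\begin{thm}\label{thm:cone}
Let $d\ge2$ and let $p(n)=c_dn^d+\dots+c_1n+1$ be an integer-valued polynomial. For $\eps>0$ consider the conditions
\begin{enumerate}
\item\label{c1} $\eps^{-d}\le c_{d-1}\le\eps c_d$;
\item\label{c2} $|c_{d-2}|+|c_{d-4}|+\dots\le\eps c_d$;
\item\label{c3} $|c_{d-3}|+|c_{d-5}|+\dots\le\eps c_{d-1}$,
\end{enumerate}
where the sums run over positive indices. If $p$ is the Ehrhart polynomial of a $d$-dimensional lattice polytope, then they hold for $\eps=d^{2d+1}$. Conversely, there is an absolute constant $C'\ge1$ such that, if they hold for $\eps=1/(C'd^{26})$, then $p$ is the Ehrhart polynomial of a $d$-dimensional lattice polytope.
\end{thm}

The first half is a weak form of well-known bounds, see \cite{BM85}. The second half is new. It requires no congruence, and it allows the volume to tend to infinity while the boundary volume stays fixed. It follows that $h^*$-vectors have positive density in every dimension (Corollary~\ref{cor:density}). It also follows that the version of Question~\ref{quest} for rational polytopes and sufficiently divisible $n$ has an exact answer (Corollary~\ref{cor:rational}).

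Question~\ref{quest} itself remains open between the two values of $\eps$. The theorem of \cite{BH18} is one of the restrictions which live in this range.

\begin{ex}
For $d\ge3$ the vector $h=(1,8,1,0,\dots,0)$ is admissible. Since $h_3=0$ and Scott's bound fails, it is not an $h^*$-vector. Nevertheless $p_h(kn)$ is an Ehrhart polynomial for all $k\ge Cd^{28}$.
\end{ex}

\subsection{Organization of the paper}
In Section~\ref{sec:ineq} we derive the consequences of Theorem~\ref{thm:cone} and describe our polytopes. They lie between the graphs of two functions on a fixed base, and their Ehrhart polynomials depend linearly on these functions. In Section~\ref{sec:cube} we construct concave functions on a cube which move the lower coefficients independently of each other. In Section~\ref{sec:real} we use them to reach the polynomial $p$ with real parameters. In Section~\ref{sec:int} we round the parameters and correct the error exactly, which proves Theorem~\ref{thm:cone}. The last part of Theorem~\ref{thm:main} is proved in Section~\ref{sec:lower}.

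\section{Inequalities and dilations in Ehrhart Theory}\label{sec:ineq}

\subsection{Known inequalities}
Ehrhart--Macdonald reciprocity states that $(-1)^d\ehr_P(-n)$ counts the interior lattice points of $nP$; see \cite{BR15}. Hence the coefficients $c_{d-1},c_{d-3},\dots$ of $\ehr_P$ depend only on the boundary of $P$. This is why the two parities are treated separately in Theorem~\ref{thm:cone}, as they are in Stapledon's decomposition \cite{Sta09}.

\begin{prop}\label{prop:nec}
Let $h$ be admissible and write $p_h(n)=\sum c_in^i$. Then
\[
c_{d-1}\ge\frac1{(d-1)!},\qquad |c_{d-j}|\le d^{2j}c_d\ \text{ for all }j,\qquad |c_{d-1-j}|\le d^{2j}c_{d-1}\ \text{ for even }j.
\]
In particular, the first half of Theorem~\ref{thm:cone} holds.
\end{prop}

\begin{proof}
The polynomial $d!\binom{n+d-i}d$ is monic and its roots have absolute value at most $d$. So its coefficient of $n^{d-j}$ has absolute value at most $d^{2j}$. Since $h_i\ge0$, the second claim follows.

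Put $a_i=(h_0+\dots+h_i)-(h_d+\dots+h_{d+1-i})$. Then $a_i\ge0$ and $a_0=a_d=1$. With $h(t)=\sum h_it^i$ we have
\[
1+\sum_{n\ge1}\bigl(p_h(n)-(-1)^dp_h(-n)\bigr)t^n=\frac{h(t)-t^{d+1}h(1/t)}{(1-t)^{d+1}}=\frac{\sum_{i=0}^d a_it^i}{(1-t)^d}.
\]
Therefore $2(c_{d-1}n^{d-1}+c_{d-3}n^{d-3}+\cdots)=\sum_ia_i\binom{n+d-1-i}{d-1}$. The first claim follows from $\sum a_i\ge2$, and the third follows in the same way as the second.
\end{proof}

\subsection{Consequences of Theorem~\ref{thm:cone}}
It is known that under large dilations a normalized $h^*$-vector approaches the vector of Eulerian numbers, which corresponds to the polynomial $n^d$ \cite{BW09,BS10}. Theorem~\ref{thm:cone} shows that the region into which it is pushed is completely filled by $h^*$-vectors. In this subsection $\eps=1/(C'd^{26})$.

\begin{proof}[Proof of the first part of Theorem~\ref{thm:main}]
Put $C=2^{26}C'^2$ and let $k\ge Cd^{28}$. The polynomial $p_h(kn)$ is integer-valued and has coefficients $k^ic_i$. Since $d^2/k\le\eps$, Proposition~\ref{prop:nec} gives the upper bound in \eqref{c1}. It also gives \eqref{c2} and \eqref{c3}, because $\sum_{j\ge1}\eps^{2j}\le\eps$. Finally, using $d\le2^{d-1}$,
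\[
k^{d-1}c_{d-1}\ge(k/d)^{d-1}\ge(2^{26}C')^{d-1}\eps^{-(d-1)}\ge\eps^{-d}.
\]
So Theorem~\ref{thm:cone} applies.
\end{proof}

\begin{cor}\label{cor:density}
For each $d\ge2$ there is $\delta>0$ such that, for all large $V$, the number of $h^*$-vectors of $d$-dimensional lattice polytopes of normalized volume $V$ lies between $\delta V^{d-1}$ and $V^{d-1}$.
\end{cor}

\begin{proof}
The upper bound follows from $0\le h_i<V$ for $i\ge1$. The vectors $(c_1,\dots,c_{d-1})$ of the integer-valued polynomials with $c_0=1$ and $c_d=V/d!$ form a translate of a fixed lattice of rank $d-1$. For large $V$, the region given by \eqref{c1}--\eqref{c3} contains the $V$-th dilate of a fixed ball.
\end{proof}

\begin{cor}\label{cor:rational}
Let $p(n)=\sum c_in^i\in\Q[n]$ have degree $d\ge2$. There is a $d$-dimensional rational polytope $P\subset\R^d$ with $|nP\cap\Z^d|=p(n)$ for all sufficiently divisible $n$ if and only if $c_0=1$, $c_{d-1}>0$ and $c_d>0$.
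\end{cor}

\begin{proof}
The conditions are necessary, since a dilate of $P$ is a lattice polytope. Conversely, if they hold and $k$ is large and sufficiently divisible, then $p(kn)$ has integer coefficients and satisfies \eqref{c1}--\eqref{c3}. Thus $p(kn)=\ehr_{P'}(n)$ for a lattice polytope $P'$, and we take $P=\frac1kP'$.
\end{proof}

\subsection{Realizing Ehrhart polynomials}
From now on $m=d-1$. All functions on polytopes will be continuous and piecewise affine. Such a function is \emph{integral} if all its affine pieces have integer coefficients. For a function $f$ on a full-dimensional lattice polytope $Q\subset\R^r$ we put
\[
S_f(n)=\sum_{x\in nQ\cap\Z^r}nf(x/n).
\]
This is linear in $f$. If $f$ is integral and nonnegative, then it can be computed level by level:
\begin{equation}\label{eq:levels}
S_f(n)=\sum_{s\ge1}|\{x\in nQ\cap\Z^r: nf(x/n)\ge s\}|.
\end{equation}

A \emph{lattice cover} of $Q$ is a finite family of lattice polytopes with union $Q$. A \emph{roof} is a nonnegative concave function which is affine on the members of some lattice cover and has integer values at their vertices. For roofs $f^+,f^-$ on $Q\subset\R^m$ we set
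\[
P(f^+,f^-)=\{(x,y)\in Q\times\R: -f^-(x)\le y\le f^+(x)\}.
\]
This is a piecewise affine version of the chimney polytopes of \cite{HPPS21}.

\begin{lem}\label{lem:count}
Let $f_0,f^+,f^-$ be roofs with $f_0,f^+\ne0$, and assume that $f^+-f_0$ and $f^-$ are integral. Then $P(f_0,0)$ and $P(f^+,f^-)$ are $d$-dimensional lattice polytopes, and
\[
\ehr_{P(f^+,f^-)}=\ehr_{P(f_0,0)}+S_{f^+-f_0}+S_{f^-}.
\]
\end{lem}

\begin{proof}
The set $P(f^+,f^-)$ is convex, and it is the convex hull of the lattice points $(v,\pm f^\pm(v))$, where $v$ runs over the vertices of the respective cover. The same applies to $P(f_0,0)$. Above $x\in nQ\cap\Z^m$ there are $1+\lfloor nf^+(x/n)\rfloor+\lfloor nf^-(x/n)\rfloor$ lattice points of $nP(f^+,f^-)$, which gives the formula.
\end{proof}

We test concavity on the \emph{walls} between affine pieces. Let a wall lie in the hyperplane $\ell=0$, where the linear part of $\ell$ is a primitive integer vector. Near a generic point of the wall, $f$ is an affine function minus a multiple of $\max(\ell,0)$. We call this multiple the \emph{bend} of $f$. Bends are linear in $f$, and $f$ is concave if and only if all its bends are nonnegative.

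For a polynomial $F$, we denote by $\|F\|$ the sum of the absolute values of its coefficients. Let
\[
V_r=\operatorname{span}_\R\{n^{r+1-2j}:0\le2j\le r\}.
\]
Then $V_m\oplus V_{m-1}$ is the space of polynomials of degree at most $d$ without constant term.

Finally, we fix $L=C_0m^6$, where $C_0$ is a sufficiently large absolute integer. The constants implied by $O(\cdot)$ and $\asymp$ are absolute. They depend neither on $d$ nor, once it is large enough, on $C_0$.

\section{Concave functions on a cube}\label{sec:cube}

In this section $r\in\{m-1,m\}$ and $r\ge2$, so that $r\asymp m$. Put $K=L-1$, $\Omega_r=[-L,L]^r$ and $\Omega_r'=[-K,K]^r$.

\subsection{Two families of functions}
On $\Omega_r$ let
\[
\delta_i=L-|x_i|,\qquad\lambda=\min(1,\delta_1,\dots,\delta_r),\qquad\psi_{i,b}=\min(b\lambda,\delta_i)\quad(1\le i\le r,\ 1\le b\le L),
\]
where $b$ is an integer. Each $\psi_{i,b}$ is concave and vanishes on the boundary.

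For $|t|\le K$ let $u(t)=\dist(t,K+2\Z)$ and $w(t)=\min(1,K-|t|)$. The graph of $u$ is a saw with $K$ teeth of height one, and the graph of $w$ is a trapezoid. For $I\subseteq\{1,\dots,r\}$ define
\[
g_I(x)=\min\bigl(\{u(x_i):i\in I\}\cup\{w(x_i):i\notin I\}\bigr)\quad\text{on }\Omega_r',
\]
and extend it by zero to $\Omega_r$. We write $g_a=g_{\{1,\dots,a\}}$ for $0\le a\le r$, and we put
\[
\Psi=\sum_{|I|=2}g_I+r^2\sum_{i,b}\psi_{i,b}.
\]
Let $\cC_r$ be the cone of all functions
\[
f=\beta\Psi+\sum_{a=0}^r\theta_ag_a\qquad\text{with}\qquad\sum_a|\theta_a|\le\beta.
\]
The real numbers $\beta,\theta_0,\dots,\theta_r$ are the \emph{parameters} of $f$.

\begin{lem}\label{lem:cube}
There is a lattice cover of $\Omega_r$ on whose members all $\psi_{i,b}$ and all $g_I$ are affine with integer coefficients. Every $f\in\cC_r$ is concave and satisfies $0\le f\le\beta r^3L^2\delta_i$ for all $i$.
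\end{lem}

\begin{proof}
Consider a unit cube of the integer grid in $\Omega_r'$. On it each $\psi_{i,b}=\min(b,\delta_i)$ is affine, and the functions $t_i=u(x_i)$ are lattice coordinates which identify the cube with $[0,1]^r$. Let $J$ be the set of indices $i$ for which the cube meets $|x_i|=K$. Then $w(x_i)=t_i$ for $i\in J$, and $w(x_i)=1$ otherwise. Hence
\begin{equation}\label{eq:local}
g_I=\min\{t_i:i\in I\cup J\},
\end{equation}
where the empty minimum is $1$. So all our functions are affine on the $r!$ lattice simplices given by the orderings of the $t_i$.

Outside $\Omega_r'$ the $g_I$ vanish. In each closed orthant, this part of $\Omega_r$ is covered by the following polytopes. Choose an index $l$ and, for each $i\ne l$, an integer $1\le b_i\le L$. Impose $0\le\delta_l\le1$ and
\[
b_i\delta_l\le\delta_i\le(b_i+1)\delta_l\ \text{ if }b_i<L,\qquad L\delta_l\le\delta_i\le L\ \text{ if }b_i=L.
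\]
Such a polytope is the convex hull of its slices $\delta_l=0$ and $\delta_l=1$, which are lattice boxes. On it we have $\lambda=\delta_l=\psi_{l,b}$. For $i\neq l$, the function $\psi_{i,b}$ equals $b\delta_l$ if $b\le b_i$, and equals $\delta_i$ otherwise. This proves the first claim.

We check the bends of $f\in\cC_r$. Outside $\Omega_r'$ only the concave functions $\psi_{i,b}$ contribute.

On a wall $t_i=t_l$ inside a unit cube, every $g_I$ has bend $0$ or $1$. By \eqref{eq:local}, the bend is $1$ exactly when $i,l\in I\cup J$ and the minimum is attained at $i$ and $l$. In that case $g_{\{i,l\}}$ also has bend $1$. So either no $g_a$ bends there, or the bend of $f$ is at least $\beta-\sum|\theta_a|\ge0$.

The remaining walls lie in $\Omega_r'\cap\{x_i=c\}$ with $c\in\Z$. There the bend of each $g_I$ has absolute value at most $2$, because $g_I$ is $1$-Lipschitz in $x_i$. The bend of $\psi_{i,L-|c|}$ is at least $1$. So the bend of $f$ is at least $\beta\bigl(r^2-2\binom r2-2\bigr)\ge0$.

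Thus $f$ is concave. It is nonnegative because it vanishes on the boundary. The upper bound follows from $0\le g_I\le\delta_i$ and $\psi_{l,b}\le b\delta_i$.
\end{proof}

\subsection{Midpoint sums}
For a polynomial $F(z)$ of degree at most $r$ put
\[
\Sigma[F](n)=(2n)^r\sum_{s=1}^nF\Bigl(\frac{2s-1}{2n}\Bigr).
\]
Let $B_j(z)$ be the Bernoulli polynomials. Their multiplication theorem gives
\begin{equation}\label{eq:bern}
\Sigma[B_j](n)=2^rB_j(\tfrac12)\,n^{r+1-j}.
\end{equation}
Since $B_j(\frac12)=0$ for odd $j$, we always have $\Sigma[F]\in V_r$.

\begin{lem}\label{lem:mid}
We have $S_{g_I}=\Sigma[F_{|I|}]$ and $S_{\psi_{i,b}}=\Sigma[\widetilde F_b]$, where
\[
F_a(z)=(Kz)^a(K-1+z)^{r-a},\qquad\widetilde F_b(z)=b(L-b+bz)(K+z)^{r-1}.
\]
\end{lem}

\begin{proof}
We use \eqref{eq:levels}. For $1\le s\le n$ put $z=1-\frac{2s-1}{2n}$. This runs over the same $n$ midpoints as in the definition of $\Sigma$.

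The set $ng_I(x/n)\ge s$ is a product. A coordinate in $I$ can take $K(2n-2s+1)=2nKz$ values, and a coordinate outside $I$ can take $2Kn-2s+1=2n(K-1+z)$ values.

For $\psi_{i,b}$ we group the levels $s'$ with $b(s-1)<s'\le bs$. At such a level, each coordinate other than $x_i$ can take $2Ln-2s+1=2n(K+z)$ values, and $x_i$ can take $2Ln-2s'+1$ values. The sum of the latter numbers over the group is $2nb(L-b+bz)$.
\end{proof}

The next proposition says that the lower coefficients can be moved in all directions.

\begin{prop}\label{prop:cube}
Put $Y=(2K)^r$ and $\kappa=e^{-2\pi}/16$. There is a polynomial
\[
W=Y(\omega_0n^{r+1}-\omega_1n^{r-1}),\qquad\omega_0\asymp m^3L^2,\quad\omega_1\asymp m^4L,
\]
such that for every $G\in V_r$ with $\|G\|\le\kappa Y$ there is $f\in\cC_r$ with $\beta=1$ and $S_f=W+G$.
\end{prop}

\begin{proof}
We first show that every polynomial $F$ with $\deg F\le r$ and $\|F\|\le K^r/2$ can be written as
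\begin{equation}\label{eq:expand}
F=\sum_a\theta_aF_a\qquad\text{with}\qquad\sum_a|\theta_a|\le1.
\end{equation}
Put $y=(K-1+z)/K$, so that $F_a=K^rz^ay^{r-a}$ and $Ky-z=K-1$. Expanding
\[
K^rz^j=K^rz^j\Bigl(\frac{Ky-z}{K-1}\Bigr)^{r-j}
\]
writes $K^rz^j$ as a combination of the $F_a$. The absolute values of its coefficients add up to at most $\bigl(\frac{K+1}{K-1}\bigr)^r\le2$. This proves \eqref{eq:expand}.

Next we represent $G=\sum_jG_jn^{r+1-2j}$ as a midpoint sum. By \eqref{eq:bern}, $G=\Sigma[F_G]$ for
\[
F_G=2^{-r}\sum_jG_j\,\frac{B_{2j}(z)}{B_{2j}(\frac12)}.
\]
Euler's formula for $\zeta(i)$ at even $i$ gives $|B_i(0)|\le4\,i!\,(2\pi)^{-i}$, and this also holds for $i=0$ and for odd $i$. Hence
\[
\|B_j\|=\sum_i\binom ji|B_i(0)|\le4e^{2\pi}j!\,(2\pi)^{-j}.
\]
For even $j\ge2$ the same formula gives $|B_j(\frac12)|=(1-2^{1-j})|B_j(0)|\ge j!\,(2\pi)^{-j}$, and $B_0=1$. Therefore $\|F_G\|\le4e^{2\pi}2^{-r}\|G\|\le K^r/4$.

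Finally, Lemma~\ref{lem:mid} gives $S_\Psi=\Sigma[K^r\sum_je_jz^j]$, where
\[
\sum_je_jz^j=\binom r2z^2\Bigl(1-\frac1K+\frac zK\Bigr)^{r-2}+\frac{r^3}K(\sigma_0+\sigma_1z)\Bigl(1+\frac zK\Bigr)^{r-1}.
\]
Here $\sigma_0=\sum_bb(L-b)$ and $\sigma_1=\sum_bb^2$ are both $\asymp L^3$. All $e_j$ are nonnegative, and
\[
e_0\asymp m^3L^2,\qquad e_2\asymp m^4L,\qquad e_j=O\bigl(m^3L^2(m/K)^{j-1}\bigr)\quad(j\ge1).
\]
In particular $\sum_{j\ge4}e_j=O(m^6/L)$, which is at most $1/4$ by the choice of $L$.

Apply \eqref{eq:expand} to $F=F_G-K^r\sum_{j\ge4}e_jz^j$, and let $f=\Psi+\sum\theta_ag_a$. Then $S_f=W+G$, where
\[
W=\Sigma\Bigl[K^r\sum_{j\le3}e_jz^j\Bigr]=Y\Bigl(\bigl(e_0+\tfrac{e_1}2+\tfrac{e_2}3+\tfrac{e_3}4\bigr)n^{r+1}-\bigl(\tfrac{e_2}{12}+\tfrac{e_3}8\bigr)n^{r-1}\Bigr).\qedhere
\]
\end{proof}

\section{The real case}\label{sec:real}

The second coefficient of $W$ is negative, and it is too large to be cancelled by $G$. We cancel it by enlarging the cube to a polytope which contributes with the opposite sign.

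\subsection{The base polytope}
For the rest of the proof we set
\[
\Lambda(x)=4-\sum_{i=1}^m\max(|x_i|-L,0),\qquad Q=\{x\in\R^m:\Lambda(x)\ge0\}.
\]
Thus $Q$ is the Minkowski sum of $\Omega_m$ and a dilated cross-polytope. The hyperplanes $x_i=\pm L$ cut $Q$ into lattice polytopes, which we call \emph{chambers}. Each chamber is a product of a cube and a dilated standard simplex. The function $\Lambda$ is integral, is affine on each chamber, and has bend $1$ on each wall between two chambers.

For $r\le1$ we put $\cC_r=\{0\}$, with $\beta=0$. Given $f\in\cC_r$ with $r\in\{m-1,m\}$, let $\hat f$ be the function on $Q$ which equals $f(x_1,\dots,x_r)$ if $(x_1,\dots,x_r)\in\Omega_r$, and is zero otherwise. Then
\begin{equation}\label{eq:hat}
S_{\hat f}=S_f\ \text{ if }r=m,\qquad S_{\hat f}=(2(L+4)n+1)\,S_f\ \text{ if }r=m-1.
\end{equation}
The upper and the lower functions of our polytopes will come from the cones
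\begin{align*}
\cK^+&=\{\alpha\Lambda+\hat f: f\in\cC_m,\ \alpha\ge m^3L^2\beta\},\\
\cK^-&=\{\gamma+\alpha\Lambda+\hat f: f\in\cC_{m-1},\ \alpha\ge m^3L^2\beta,\ \gamma\ge0\}.
\end{align*}
Their parameters are $\alpha$, the constant $\gamma$ in the case of $\cK^-$, and the parameters of $f$.

\begin{lem}\label{lem:cones}
The functions in $\cK^+$ and $\cK^-$ are nonnegative and concave. Those with integer parameters are integral roofs.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cube}, $\hat f$ can have negative bends only on the walls $x_i=\pm L$, and there its bend is at least $-m^3L^2\beta$. This is compensated by $\alpha\Lambda$.

For the lattice cover we use the chambers on which $\hat f$ vanishes, together with the members of the cover in Lemma~\ref{lem:cube}. In the case of $\cK^-$, the latter are multiplied by the intervals $[-L-4,-L]$, $[-L,L]$ and $[L,L+4]$.
\end{proof}

Let $U_m=S_\Lambda$. Let $U_{m-1}$ be the component in $V_{m-1}$ of $S_1(n)=n\,\ehr_Q(n)$. Put $X=2L$.

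\begin{lem}\label{lem:U}
We have $U_m\in V_m$ and $\|S_\Lambda\|,\|S_1\|=O(X^m)$. The leading coefficients $\nu_r$ of the $U_r$ satisfy $\nu_m\asymp X^m$ and $\nu_{m-1}\asymp mX^{m-1}$. If $r\in\{m-1,m\}$ and $r\ge2$, then
\[
U_r=\nu_r(n^{r+1}+\eta_rn^{r-1}+Z_r),\qquad\text{where }\eta_r\asymp m^2/L^2,\quad Z_r\in V_r,\quad\|Z_r\|=O(m^4/L^4).
\]
\end{lem}

\begin{proof}
Let $A_e(t)=\sum_j\binom ej2^j\binom tj$ be the Ehrhart polynomial of the $e$-dimensional cross-polytope. Its generating function is $(1+q)^e/(1-q)^{e+1}$. The number of $x\in\Z^m$ with $\sum_i\max(|x_i|-Ln,0)\le t$ is the coefficient of $q^t$ in
\[
\frac1{1-q}\Bigl(Xn+\frac{1+q}{1-q}\Bigr)^m.
\]
Put $E_e(t)=\sum_{s=0}^{t-1}A_e(s)=\sum_j\binom ej2^j\binom t{j+1}$. By \eqref{eq:levels} we obtain
\[
S_1=\sum_{e=0}^m\binom me(Xn)^{m-e}\,nA_e(4n),\qquad S_\Lambda=\sum_{e=0}^m\binom me(Xn)^{m-e}E_e(4n).
\]
Reciprocity gives $A_e(-1-t)=(-1)^eA_e(t)$, and so $E_e(-t)=(-1)^{e+1}E_e(t)$. Since also $E_e(0)=0$, we get $S_\Lambda\in V_m$.

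We have $\|\binom{4n}j\|=\binom{j+3}j\le2^{j+3}$. Hence $A_e(4n)$ and $E_e(4n)$ have norm at most $16\cdot5^e$. In both sums, the summand with index $e$ therefore has norm at most $16X^m(5m/X)^e$, and it involves only the powers $n^{d-i}$ with $0\le i\le e$. It follows that, for each fixed $i$, the coefficient of $n^{d-i}$ is given by the summand $e=i$ up to an error $O(m^{i+1}X^{m-i-1})$. The terms of lower degree have total norm $O(m^{i+1}X^{m-i-1})$ as well.

For $S_1$ the main term is $\binom miX^{m-i}$, which we use for $i=1$ and $i=3$. For $S_\Lambda$ we have $E_0(t)=t$ and $E_2(t)=\frac23t^3+\frac13t$, so the main terms for $i=0$ and $i=2$ are $4X^m$ and $\frac43\binom m2X^{m-2}$. All the claims follow.
\end{proof}

\subsection{Reaching a polynomial with real parameters}
We say that $T\in V_r$ is \emph{$\eps$-dominated} if its coefficient $\tau$ of $n^{r+1}$ is positive and $\|T-\tau n^{r+1}\|\le\eps\tau$.

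\begin{lem}\label{lem:steer}
There is $\eps_0\asymp m^{-2}L^{-3}$ with the following property. Let $r\in\{m-1,m\}$ and let $T\in V_r$ be $\eps_0$-dominated, with leading coefficient $\tau$. Then $T=\xi U_r+S_f$ for some $\xi>0$ and $f\in\cC_r$, where
\[
\xi\asymp\tau/\nu_r,\qquad\beta=O\bigl(\tau/(m^2L^3X^r)\bigr),\qquad\|S_f\|=O(\tau).
\]
\end{lem}

\begin{proof}
If $r\le1$, then $V_r$ is spanned by $U_r$ and we take $f=0$. Let $r\ge2$. In the notation of Proposition~\ref{prop:cube}, we have $Y\asymp X^r$. Put $\xi_0=Y\omega_1/(\nu_r\eta_r)$. The terms in $n^{r-1}$ then cancel in
\[
\xi_0U_r+W=\tau_0n^{r+1}+Z,\qquad\text{where }\tau_0=Y(\omega_0+\omega_1/\eta_r),\quad Z=(Y\omega_1/\eta_r)Z_r.
\]
Since $\omega_1/\eta_r\asymp m^2L^3$, we have $\tau_0\asymp\xi_0\nu_r\asymp m^2L^3Y$. Moreover $\|Z\|=O(m^6/L)\,Y\le\kappa Y/2$ by the choice of $L$.

Choose $\eps_0\asymp m^{-2}L^{-3}$ so that $\eps_0\tau_0\le\kappa Y/2$, and put
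\[
\beta=\tau/\tau_0,\qquad G=(T-\tau n^{r+1})/\beta-Z.
\]
Then $\|G\|\le\kappa Y$, so Proposition~\ref{prop:cube} gives $f_1\in\cC_r$ with $S_{f_1}=W+G$. We take $f=\beta f_1$ and $\xi=\beta\xi_0$. The last bound follows from $\|W+G\|=O(m^3L^2Y)=O(\tau_0)$.
\end{proof}

\begin{prop}\label{prop:real}
There is $\eps_1\asymp m^{-2}L^{-4}$ with the following property. Let $T^+\in V_m$ and $T^-\in V_{m-1}$ be $\eps_1$-dominated, with leading coefficients satisfying $\tau^-\le\eps_1\tau^+$. Then there are $f^+\in\cK^+$ and $f^-\in\cK^-$ such that
\[
S_{f^+}+S_{f^-}=T^++T^-.
\]
\end{prop}

\begin{proof}
Let $\eps_1=c\,\eps_0/L$, where $c>0$ is a small absolute constant. By Lemma~\ref{lem:steer} we can write $T^-=\gamma U_{m-1}+S_f$ with $\gamma>0$ and $f\in\cC_{m-1}$. Put
\[
f^-=\gamma+m^3L^2\beta\Lambda+\hat f\in\cK^-.
\]
By \eqref{eq:hat} and Lemma~\ref{lem:U}, the component of $S_{f^-}$ in $V_{m-1}$ is $T^-$. The bounds in Lemmas~\ref{lem:U} and~\ref{lem:steer} give
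\[
\|S_{f^-}\|=O\bigl(\gamma X^m+m^3L^2\beta X^m+L\|S_f\|\bigr)=O(L\tau^-)=O(c\,\eps_0\tau^+).
\]
Hence, for small $c$, the polynomial $T=T^++T^--S_{f^-}$ lies in $V_m$ and is $\eps_0$-dominated.

We apply Lemma~\ref{lem:steer} again and write $T=\alpha S_\Lambda+S_{f'}$ with $f'\in\cC_m$. The parameter $\beta'$ of $f'$ satisfies $m^3L^2\beta'=O(m/L)\,\alpha\le\alpha$. So $f^+=\alpha\Lambda+\hat f'$ lies in $\cK^+$.
\end{proof}

\section{The integral case}\label{sec:int}

Rounding the parameters in Proposition~\ref{prop:real} causes an error which is an integer-valued polynomial of bounded size. We remove it with $d$ small tents placed on the upper boundary of the polytope.

\subsection{Tents}
For $a\ge0$ and $y\in\R^a$ put
\[
\rho_a(y)=y_1+\dots+y_a+(a+1)\max(0,-y_1,\dots,-y_a).
\]
This is the gauge function of the simplex with vertices $\mathbf e_1,\dots,\mathbf e_a$ and $\mathbf e_0=-\mathbf e_1-\dots-\mathbf e_a$. Each $y\in\Z^a$ is uniquely a combination of $\mathbf e_0,\dots,\mathbf e_a$ with nonnegative integer coefficients of which at least one is zero, and $\rho_a(y)$ is the sum of these coefficients. With $[j]=1+t+\dots+t^{j-1}$, this gives
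\begin{equation}\label{eq:gauge}
\sum_{y\in\Z^a}t^{\rho_a(y)}=\frac{[a+1]}{(1-t)^a}.
\end{equation}

There are exactly $d=m+1$ pairs of integers $(a,b)$ with $0\le a\le b$ and $a+b\in\{m-1,m\}$. There are $2m\ge d$ chambers of $Q$ in which exactly one coordinate lies outside $(-L,L)$, and we call them \emph{prisms}. No two prisms share a wall. We assign a different prism $\Pi$ to each pair and choose lattice coordinates $y$ on it as follows.
\begin{itemize}
\item If $a+b=m$, then $\Pi=[-L,L]^{m-1}\times[-2,2]$, and we put $\rho=\rho_a(y')+\rho_b(y'')$.
\item If $a+b=m-1$, then $\Pi=[-L,L]^{m-1}\times[0,4]$ with the facet $y_m=0$ on the boundary of $Q$, and we put $\rho=\rho_a(y')+\rho_b(y'')+y_m$.
\end{itemize}
Here $y'$ consists of the first $a$ coordinates and $y''$ of the next $b$. In both cases $\rho$ is convex, and $\rho\le D$ on $\Pi$, where $D=(2m+2)L$. The set $R=\{y\in\Pi:\rho(y)\le1\}$ is an $m$-dimensional lattice polytope contained in $[-1,1]^m$.

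The \emph{tent} of the pair is the integral function $\chi=\max(0,1-\rho)$. It is affine on lattice simplices which cover $R$. Its \emph{pedestal} is the function $\phi$ on $\Pi$ whose graph is the upper boundary of
\[
\conv\bigl((\Pi\times\{0\})\cup(R\times\{1\})\bigr).
\]
Thus $\phi$ is the smallest concave function with $\phi\ge0$ on $\Pi$ and $\phi\ge1$ on $R$, and it equals $1$ exactly on $R$. In particular, $\phi$ is at most the distance to any facet of $\Pi$ which is not in the boundary of $Q$. So we can extend $\chi$ and $\phi$ by zero to $Q$. We number the resulting functions $\chi_1,\dots,\chi_d$ and $\phi_1,\dots,\phi_d$.

\begin{lem}\label{lem:gen}
Let $q$ be an integer-valued polynomial of degree at most $d$ with $q(0)=0$. Then $q=\sum_j\mu_jS_{\chi_j}$ for some integers $\mu_j$ with
\[
|\mu_j|\le d\,2^{d+3}\max_{1\le n\le d}|q(n)|.
\]
\end{lem}

\begin{proof}
Let $\chi$ be the tent of $(a,b)$. A lattice point $y$ of $\R^m$, respectively of the half-space $y_m\ge0$, contributes $\max(0,n-\rho(y))$ to $S_\chi(n)$. So \eqref{eq:gauge} gives, in both cases,
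\[
\sum_{n\ge1}S_\chi(n)t^n=\frac t{(1-t)^2}\sum_yt^{\rho(y)}=\frac{t\,[a+1][b+1]}{(1-t)^{d+1}}.
\]
Now $[a+1][b+1]-[a][b+2]=t^a+\dots+t^b$, where $[0]=0$. The intervals $\{a,\dots,b\}$ belonging to our pairs form a chain, in which every size from $1$ to $m+1$ occurs once. Hence each of $1,t,\dots,t^m$ is a signed sum of at most four of the products $[a+1][b+1]$.

Finally, $(1-t)^{d+1}\sum_nq(n)t^n$ is an integer combination of $t,\dots,t^d$. Its coefficients have absolute value at most $2^{d+1}\max_{1\le n\le d}|q(n)|$.
\end{proof}

\begin{lem}\label{lem:ped}
Let $H\ge1$ and $0\le\mu_j\le H/D$ be integers, and let $g\in\cK^+$ have integer parameters. Then
\[
H\Bigl(\Lambda+\sum_j\phi_j\Bigr)+\sum_j\mu_j\chi_j+g
\]
is a roof on $Q$.
\end{lem}

\begin{proof}
Consider one pair, and drop the index $j$. The function $1-\max(0,\rho-1)/D$ is concave and nonnegative on $\Pi$, and it equals $1$ on $R$. So it is an upper bound for $\phi$. Since $\mu\le H/D$, it follows that
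\[
H\phi+\mu\chi\le H+\mu(1-\rho)\quad\text{on }\Pi,
\]
with equality on $R$. The right-hand side is concave, so $H\phi+\mu\chi$ has no negative bend at a point of $R$. Outside $R$ it agrees with the concave function $H\phi$. Hence it is concave on $\Pi$.

On a wall between $\Pi$ and another chamber its bend is at least $-H$, and this is compensated by $H\Lambda$. Together with Lemma~\ref{lem:cones}, this proves concavity.

It remains to find a lattice cover. On $\Omega_m$ all the summands other than $g$ are constant, and we use the cover for $g$. On every other chamber, $g$ and $\Lambda$ are affine and integral. On an assigned prism we use the domains of linearity of $\phi$, with $R$ subdivided into the simplices on which $\chi$ is affine. These are lattice polytopes, and $\phi$ and $\chi$ are integers at their vertices.
\end{proof}

\subsection{A proof of Theorem~\ref{thm:cone}}
By Proposition~\ref{prop:nec}, only the second half remains. Below, $C_1$ and $C_2$ are absolute constants, which may depend on $C_0$. We use freely that a fixed power of $d$ is bounded by an exponential in $d$.

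\begin{proof}[Proof of Theorem~\ref{thm:cone}]
We first describe the rounding. Let $f^\pm\in\cK^\pm$. Round each $\theta_a$ towards zero, round $\beta$ and $\gamma$ up, and replace $\alpha$ by $\lceil\alpha\rceil+m^3L^2$. This gives functions $\bar f^\pm\in\cK^\pm$ with integer parameters. By Lemma~\ref{lem:cube}, $|\bar f^\pm-f^\pm|=O(m^3L^3)$ on $Q$. The error polynomial
\[
q=S_{f^+}+S_{f^-}-S_{\bar f^+}-S_{\bar f^-}
\]
lies in $V_m\oplus V_{m-1}$. Since $nQ$ has at most $(3Ln)^m$ lattice points, it satisfies
\[
|q(n)|=O\bigl(m^3L^3\,d\,(3Ld)^m\bigr)\quad\text{for }1\le n\le d.
\]
Recall that $L\le C_0d^6$. So there is a positive integer $M\le(C_1d^7)^d$, depending only on $d$, such that
\begin{equation}\label{eq:M}
d\,2^{d+3}\max_{1\le n\le d}|q(n)|\le M
\end{equation}
for all choices of $f^\pm$.

Next we fix a starting polytope. Put $H=2MD$ and
\[
f_0=H\Bigl(\Lambda+\sum_j\phi_j\Bigr)+M\sum_j\chi_j,\qquad p_0=\ehr_{P(f_0,0)}.
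\]
By Lemma~\ref{lem:ped}, $f_0$ is a roof. We have $f_0\le6H$, so $P(f_0,0)$ has volume at most $6H(3L)^m$. Proposition~\ref{prop:nec} gives
\[
\|p_0\|\le(d+1)d^{2d}\cdot6H(3L)^m\le(C_2d^{15})^d.
\]
We choose the constant $C'$ so large that $\eps=1/(C'd^{26})$ satisfies, for all $d\ge2$,
\[
\eps\le1/2,\qquad4\eps\le\eps_1,\qquad(C_2d^{15})^d\le\eps^{-(d-1)}.
\]
The second condition is possible because $\eps_1\asymp C_0^{-4}m^{-26}$. The third holds if $C'\ge2^{15}C_2^2$.

Now let $p$ satisfy \eqref{c1}--\eqref{c3}. By \eqref{c1} we have $\|p_0\|\le\eps c_{d-1}\le\eps c_d$. Since $p(0)=p_0(0)=1$, we can write $p-p_0=T^++T^-$ with $T^+\in V_m$ and $T^-\in V_{m-1}$. By \eqref{c1}--\eqref{c3}, both $T^+$ and $T^-$ are $4\eps$-dominated, and their leading coefficients satisfy $\tau^-\le4\eps\tau^+$. So Proposition~\ref{prop:real} gives $f^\pm\in\cK^\pm$ with $S_{f^+}+S_{f^-}=p-p_0$.

Round these functions as above. The error polynomial
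\[
q=p-p_0-S_{\bar f^+}-S_{\bar f^-}
\]
is integer-valued, because $p$ and $p_0$ are integer-valued and $\bar f^\pm$ are integral. By Lemma~\ref{lem:gen} and \eqref{eq:M}, we have $q=\sum_j\mu_jS_{\chi_j}$ with integers $|\mu_j|\le M$. Since $0\le M+\mu_j\le H/D$, Lemma~\ref{lem:ped} shows that
\[
f=f_0+\sum_j\mu_j\chi_j+\bar f^+
\]
is a roof. The function $f-f_0$ is integral, and $\bar f^-$ is an integral roof by Lemma~\ref{lem:cones}. By Lemma~\ref{lem:count}, $P(f,\bar f^-)$ is a $d$-dimensional lattice polytope with Ehrhart polynomial
\[
p_0+q+S_{\bar f^+}+S_{\bar f^-}=p.\qedhere
\]
\end{proof}

\section{Necessity of the dilation}\label{sec:lower}

We use Hensley's theorem \cite{Hen83}: if a $d$-dimensional lattice polytope has exactly $I\ge1$ interior lattice points, then its volume is bounded in terms of $d$ and $I$. By reciprocity, a polytope with Ehrhart polynomial $p_h(kn)$ has
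\begin{equation}\label{eq:interior}
(-1)^dp_h(-k)=\sum_{i=0}^dh_i\binom{k+i-1}d
\end{equation}
interior lattice points. Its normalized volume is $k^d\sum_ih_i$.

\begin{prop}
Let $1\le k<d$, and let $h=(1,N,0,\dots,0,1)\in\Z^{d+1}$ with $N$ large. Then $h$ is admissible, but $p_h(kn)$ is not the Ehrhart polynomial of a lattice polytope.
\end{prop}

\begin{proof}
The inequalities \eqref{eq:adm} are immediate. Since $k<d$, the number \eqref{eq:interior} equals $\binom{k+d-1}d$, which is positive and independent of $N$. The volume tends to infinity with $N$, so Hensley's theorem excludes all large $N$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

The last example shows that the threshold would remain at least linear in $d$ if we assumed more of the classical inequalities.

\begin{ex}
Let $h$ be the coefficient vector of
\[
1+t+\dots+t^d+N\bigl(t^{\lfloor d/2\rfloor}+t^{\lceil d/2\rceil}\bigr).
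\]
It is positive, symmetric and unimodal. So it is admissible, and it also satisfies Stanley's inequalities $h_0+\dots+h_i\le h_d+\dots+h_{d-i}$ from \cite{Sta91} and Hibi's inequalities $h_1\le h_i$ for $1\le i<d$ from \cite{Hib94}. For $k\le d/2$ the number \eqref{eq:interior} is again positive and independent of $N$. Hence $p_h(kn)$ is not an Ehrhart polynomial when $N$ is large.
\end{ex}

\end{document}
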